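\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\renewcommand{\O}{\mathcal{O}}
\renewcommand{\P}{\mathbb{P}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\locus}{locus}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\RatCurves}{RatCurves^n}

\begin{document}

\title{Chains of three lines on complex contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex-projective contact manifold with $b_2(X)=1$, other
than projective space. Kebekus stated that the contact lines through a
general point of $X$ are smooth, have distinct tangents there, meet
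nowhere else, and sweep out a cone over a smooth, irreducible base. Two
steps of his argument are incomplete, and the full statement has been
available only through the recent classification of contact manifolds,
which rests on moduli spaces of conics.

We give a short proof that uses only lines. On a chain of three lines,
the product of the O'Neill pairings at the two joints turns out to
depend only on the ends of the chain, and this produces enough sections
of the contact line bundle. The same construction shows that $X$ is
homogeneous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Complex contact manifolds arise in Riemannian geometry as twistor spaces
of quaternion-K\"ahler manifolds. In the Fano case they are studied
mostly through their rational curves of least degree. According to the
main theorem of Kebekus' paper \cite{Keb05}, these curves behave at a
general point like the lines of a projective embedding. The purpose of
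this note is to prove that theorem in full, by an elementary argument.

\subsection{Setup and statement of the main result}

Let $X$ be a complex projective manifold of dimension $2n+1$ with a
contact structure
$$
0 \longrightarrow F \longrightarrow T_X \xrightarrow{\ \theta\ } L
\longrightarrow 0.
$$
Thus $L$ is a line bundle, and the O'Neill tensor $N: F\otimes F\to L$,
$N(\vec u,\vec v)=\theta([\vec u,\vec v])$, is everywhere
non-degenerate. The words ``perpendicular'', ``isotropic'' and
``Lagrangian'' always refer to $N$. A \emph{contact line} is a rational
curve on which $L$ has degree one. If $H\subset\RatCurves(X)$ is a
family of contact lines, we write $H_x$ for the set of its members that
pass through $x$, and $\locus(H_x)\subset X$ for their union.

\begin{thm}\label{thm:main}
Suppose that $b_2(X)=1$ and $X\not\cong\P^{2n+1}$. Let $H$ be an
irreducible component of $\RatCurves(X)$ whose members are contact
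lines, and let $x\in X$ be a general point. Then
\begin{enumerate}
\item every member of $H_x$ is a smooth curve,
\item $H_x$ is irreducible,
\item distinct members of $H_x$ have distinct tangents at $x$, and
\item distinct members of $H_x$ have no common point besides $x$.
\end{enumerate}
Moreover, $\locus(H_x)$ is isomorphic to a projective cone whose base is
smooth and irreducible.
\end{thm}

The hypotheses of Theorem~\ref{thm:main} are in force throughout. We
prove (2) first. All other assertions are then quick consequences of the
following.

\begin{thm}\label{thm:bpf}
The line bundle $L$ is globally generated.
\end{thm}

As in \cite{Keb05}, the point $x$ in Theorem~\ref{thm:main} is general.
Our construction also removes this restriction, since it gives a new
proof of the homogeneity theorem of \cite{OAI26}. That result is not
used in the proof of Theorem~\ref{thm:main}.

\begin{cor}\label{cor:homog}
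The group $\Aut^0(X)$ acts transitively on $X$. Consequently,
Theorem~\ref{thm:main} holds at every point.
\end{cor}

\subsection{Earlier work}

Property (1) is due to \cite{Keb01}. Properties (3) and (4) are proved
in \cite{Keb05}, the first by a long study of jet bundles on pairs of
tangent curves. The argument given there for (2) has a gap, found by
Kebekus and Buczy\'nski; see \cite[Rem.~3.2]{Buc10} and
\cite[Sect.~2.2]{BKK22}. The corrected version of \cite{Buc10} also
points out that \cite{Keb05} identifies $\locus(H_x)$ with a cone only
up to normalization.

The complete statement follows from the homogeneity of contact Fano
manifolds, proved by OpenAI \cite{OAI26} and by Hu, Liu and Wan
\cite{HLW26a,HLW26b}. Fu \cite{Fu26} has given a simplified account. The
proofs in \cite{OAI26,HLW26b,Fu26} start from Kebekus' results on
tangent directions and select a pair of lines by means of the secant
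geometry of Legendrian varieties. They smooth the pair to a conic
transverse to $F$, extend a two-point tensor across the boundary of a
compactified space of conics, and descend it. Hu, Liu and Wan obtain (2)
along the way, from the vector fields that the conics provide.

The present proof needs no secant varieties, no smoothing and no moduli
of conics, and it uses no result of \cite{Keb05}. It does borrow several
ideas. The plan of constructing a section of $L\boxtimes L$ on a proper
family over $X\times X$ and descending it is that of \cite{OAI26}. The
divisors swept out by chains of two lines were introduced by
Wi\'sniewski \cite{Wis00} and studied by Buczy\'nski \cite{Buc10}, who
related them to the Killing form and the Lie bracket. Approaching (2)
through a Stein factorization and simple connectedness is the strategy
of \cite{Keb05}. Testing a finite cover by lifting minimal rational
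curves goes back to Hwang and Mok \cite[Lem.~4.2]{HM01}, and the special
role of linear families of tangent directions appears in \cite{Hwa07}.
What seems to be new is the pair of sections $\kappa$ and $B$ of
Section~\ref{sec:chains}, and the use made of them.

\subsection{Outline of this paper}

Section~\ref{sec:facts} collects standard facts. In
Section~\ref{sec:chains} we observe that the O'Neill pairing at the
joint of a chain of two lines with vertices $x,y,z$ is naturally an
element
$$
\kappa(x,y,z)\in L_x\otimes L_y^{-1}\otimes L_z .
$$
For a chain of three lines with vertices $x,y,z,x'$, the inner factors
cancel:
$$
B=\kappa(x,y,z)\cdot\kappa(y,z,x')\in L_x\otimes L_{x'}.
$$
The chains with given ends form a compact space, so $B$ is locally
constant on it. We use this twice. In Section~\ref{sec:perp} it shows
that $B$ does not vanish identically, which leads to irreducibility in
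Section~\ref{sec:irred}. In Section~\ref{sec:proofs} it shows that $B$
descends to $X\times X$, and the main results follow.

\section{Known facts}\label{sec:facts}

Nothing in this section is new. We include the short proofs of the
statements that are specific to contact manifolds.

\subsection{The manifold $X$}

Since $b_2(X)=1$ and $L$ has degree one on some curve, $L$ is ample. The
tensor $N$ gives $-K_X=(n+1)L$, so $X$ is Fano. Hence $X$ is simply
connected, it has no non-zero holomorphic forms of positive degree, and
$\Pic(X)=\mathbb Z\cdot L$. In particular, every non-zero effective
divisor meets every curve, and every member of $|L|$ is irreducible.

\begin{fact}[{cf.~\cite[Thm.~2.5]{BKK22}}]\label{fact:n}
We have $n\geq 2$.
\end{fact}

\begin{proof}
If $n=0$, then $X\cong\P^1$. If $n=1$, the contact sequence and
$c_1c_2=24$ give $c_3(X)=L\cdot c_2(X)-L^3=12-L^3$. Since
$c_3(X)=4-b_3(X)$, we get $L^3\geq 8$. But a Fano threefold with
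$\Pic(X)=\mathbb Z\cdot L$ and $-K_X=2L$ has $L^3\leq 5$, see
\cite[Sect.~3.3]{IP99}.
\end{proof}

\subsection{Contact lines}

We use the basic theory of rational curves from \cite[Chapt.~II]{Kol96}.
Curves of degree one cannot break, so $H$ is a normal projective
variety. Its dimension is at least $(n+1)+\dim X-3=3n-1$. Let
$\pi:U\to H$ be the universal $\P^1$-bundle and $\iota:U\to X$ the
evaluation map, and set $U_x:=\iota^{-1}(x)$. From now on, a \emph{line}
is a fiber of $\pi$ together with its map $f:\P^1\to X$. Lines are
tangent to $F$, because $\theta\circ df:\O(2)\to\O(1)$ must vanish.

\begin{fact}[{Bend and break, \cite[Sect.~II.5]{Kol96}}]\label{fact:bb}
If $x\ne y$, only finitely many pairs $(a,b)\in U\times_HU$ satisfy
$\iota(a)=x$ and $\iota(b)=y$.
\end{fact}

\begin{fact}[{\cite[Prop.~4.1]{Keb01}}]\label{fact:dim}
We have $\dim U=3n$. The map $\iota$ is surjective, and all its fibers
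have pure dimension $n-1$.
\end{fact}

\begin{proof}
Let $f_t$ be a family of lines with $f_t(0)=x$, and let $\zeta$ be a
coordinate on $\P^1$. In a local frame of $L$, the identity
$\theta(\partial_\zeta f)=0$ gives
$\partial_\zeta\,\theta(\partial_tf)=d\theta(\partial_\zeta
f,\partial_tf)$. As $\partial_tf$ vanishes at $\zeta=0$, the section
$\theta(\partial_tf)$ of $\O(1)$ has a double zero and is therefore
zero. So each component of $\locus(H_x)$ is generically tangent to $F$.
Its general tangent space is then isotropic, and its dimension is at
most $n$. Fact~\ref{fact:bb} gives $\dim U_x\leq n-1$ for every $x$.
Since $\dim U\geq 3n$, all assertions follow.
\end{proof}

A line is \emph{free} if $f^*T_X$ is nef. There is a dense Zariski-open
set $X^0\subset X$ such that every line meeting $X^0$ is free. At a free
line, the space of maps $\P^1\to X$ is smooth with tangent space
$H^0(f^*T_X)$. The corresponding point of $H$ is smooth and is
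determined by the curve $f(\P^1)$, and $\iota$ is smooth along the line.
See \cite[Sects.~II.1--II.3]{Kol96}.

\begin{fact}[{\cite[Lem.~3.5]{Keb01}}]\label{fact:split}
A free line $f$ is an immersion. There is a subbundle
$P\cong\O(2)\oplus\O(1)^{\oplus n-1}$ of $f^*F$ such that $f^*T_X/P$ is
trivial. In particular, a section of $f^*T_X$ that has a zero takes its
values in $P$.
\end{fact}

\begin{proof}
The contact sequence and $H^1(f^*T_X(-1))=0$ give $h^1(f^*F(-1))\leq 1$.
So $f^*F$ has at most one negative summand, and that has degree $-1$.
The tensor $N$ makes the splitting type symmetric under $d\mapsto 1-d$,
and $df\neq0$ forces a summand of degree at least two. Hence
$$
f^*F\cong\O(2)\oplus\O(1)^{\oplus n-1}\oplus\O^{\oplus n-1}\oplus\O(-1),
$$
and $df$ is an isomorphism onto $\O(2)$. If $P$ is the positive part,
then $f^*T_X/P$ is nef of degree zero, hence trivial.
\end{proof}

If $u\in U$ lies on a free line, let $P_u\subset F_{\iota(u)}$ be the
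fiber of $P$ at $u$, and let $\tau(u)\in\P(F_{\iota(u)})$ be the tangent
direction of the line at $u$. Here $\P$ denotes the space of
one-dimensional subspaces.

\begin{fact}[{cf.~\cite[Sect.~1]{Hwa01}}]\label{fact:tangent}
Let $a\neq b$ be two points of a free line, and let $x=\iota(a)$.
\begin{enumerate}
\item The map $\tau:U_x\to\P(F_x)$ is an immersion at $a$, and the image
  of its differential is the tangent space of $\P(P_a)$.
\item Near $(a,b)$, the pairs $(a',b')\in U\times_HU$ with $\iota(a')=x$
  form a manifold of dimension $n$. On it, $(a',b')\mapsto\iota(b')$ is
  an immersion whose differential has image $P_{b'}$.
\end{enumerate}
\end{fact}

\begin{proof}
The first-order deformations of $f$ that fix $f(a)$ are the sections of
$P(-a)$. Their derivatives at $a$ fill $P_a$, and their values at $b$
fill $P_b$. In both cases the kernel is one-dimensional and consists of
reparameterizations.
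\end{proof}

\subsection{Finite covers}

\begin{fact}\label{fact:cover}
Let $\nu:Z\to X$ be finite and surjective, with $Z$ normal and
irreducible.
\begin{enumerate}
\item If $\deg\nu>1$, the points where $\nu$ is not \'etale form a
  non-empty divisor.
\item If $\alpha:V\to Z$ is a morphism and $\nu\circ\alpha$ is smooth at
  $v$, then $\nu$ is \'etale at $\alpha(v)$.
\end{enumerate}
\end{fact}

\begin{proof}
Item (1) is purity of the branch locus together with $\pi_1(X)=1$. In
(2), a local analytic section of $\nu\circ\alpha$ through $v$ yields a
local section of $\nu$ through $\alpha(v)$. Its image is a neighborhood
of $\alpha(v)$, because $Z$ is locally irreducible.
\end{proof}

\section{Chains of lines}\label{sec:chains}

\begin{defn}
A \emph{chain of length $k$} is a tuple $c=(a_1,b_1,\dots,a_k,b_k)$ of
points of $U$ with $\pi(a_i)=\pi(b_i)$ and $\iota(b_i)=\iota(a_{i+1})$.
Its \emph{vertices} are $\iota(a_1),\iota(b_1),\dots,\iota(b_k)$, and
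the first and last of these are its \emph{ends}. We write $\Ch_k$ for
the reduced space of all such chains.
\end{defn}

We allow $a_i=b_i$, and we allow lines to coincide. The space $\Ch_k$ is
therefore projective.

\subsection{The sections $\kappa$ and $B$}

A line $f$ is canonically the projectivization of the two-dimensional
space $S=H^0(f^*L)^\vee$. A point $a$ of the line corresponds to the
subspace $L^{-1}_{f(a)}\subset S$. Given two points $a,b$, choose
generators $\hat a,\hat b$ of their subspaces and consider the tangent
vector
$$
\frac{d}{d\varepsilon}\Big|_{\varepsilon=0}
f\bigl([\hat a+\varepsilon\hat b]\bigr)\in F_{f(a)}.
$$
It is homogeneous of degree $1$ in $\hat b$ and of degree $-1$ in
$\hat a$, so it defines an element
$$
t(a,b)\in L_{\iota(b)}\otimes L_{\iota(a)}^{-1}\otimes F_{\iota(a)}.
$$
Since $U$ is the projectivization of the vector bundle
$(\pi_*\iota^*L)^\vee$, this is a regular section over all of
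$U\times_HU$. It vanishes if $a=b$. If $a\neq b$ and $f$ is immersive at
$a$, it spans the tangent direction of the line at $a$.

For a chain of length two with vertices $x,y,z$, set
$$
\kappa(a_1,b_1,a_2,b_2):=N\bigl(t(b_1,a_1),\,t(a_2,b_2)\bigr)\in
L_x\otimes L_y^{-1}\otimes L_z.
$$
For a chain $c$ of length three with vertices $x,y,z,x'$, set
$$
B(c):=\kappa(a_1,b_1,a_2,b_2)\cdot\kappa(a_2,b_2,a_3,b_3)\in
L_x\otimes L_{x'}.
$$
These are regular sections of line bundles on $\Ch_2$ and $\Ch_3$. For a
chain of immersed lines, $B(c)\neq0$ if and only if $a_i\neq b_i$ for
all $i$ and the lines are not perpendicular at either joint.

\subsection{Chains with fixed ends}

\begin{lem}\label{lem:two}
Let $c\in\Ch_2$ have vertices $x\neq y\neq z$. If $\kappa(c)\neq0$, then
$c$ is isolated among the chains of length two with ends $x,z$.
\end{lem}

\begin{proof}
Otherwise $c$ lies on a complete irreducible curve of such chains. On
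this curve, $\kappa$ is a non-zero section of the pull-back of $L^{-1}$
by the middle vertex. As $L$ is ample, the middle vertex is constant.
This contradicts Fact~\ref{fact:bb}.
\end{proof}

\begin{lem}\label{lem:three}
Among the chains of length three with given ends $x,x'$, the section $B$
is constant on each connected component. In particular, it takes only
finitely many values.
\end{lem}

\begin{proof}
These chains form a projective set, on which $B$ is a regular function
with values in the fixed vector space $L_x\otimes L_{x'}$.
\end{proof}

\begin{lem}\label{lem:velocity}
Let $c\in\Ch_2$ consist of free lines, with $a_i\neq b_i$ and with ends
$x,z$. Take an analytic arc in $\Ch_2$ through $c$ along which, at $c$,
the end $x$ has velocity zero and $z$ has velocity $\vec v\in F_z$. Then
$\vec v$ is perpendicular to $\tau(b_2)$.
\end{lem}

\begin{proof}
Parameterize the lines along the arc so that the marked points are $0$
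and $\infty$. Differentiation gives sections $s_i$ of $f_i^*T_X$ with
$s_1(0)=0$, $s_1(\infty)=s_2(0)$ and $s_2(\infty)=\vec v$. By
Fact~\ref{fact:split}, $s_1$ takes values in $F$. So the section
$\theta(s_2)$ of $\O(1)$ has two zeros, and vanishes. Now $N(df_2,s_2)$
is a section of $\Omega^1_{\P^1}\otimes f_2^*L\cong\O(-1)$, and vanishes
as well.
\end{proof}

\section{Lines that are not perpendicular}\label{sec:perp}

We do not know yet that $U_x$ is irreducible, so the next statement has
to be proved for each component separately.

\begin{prop}\label{prop:perp}
If $x\in X$ is general, then every irreducible component of $U_x$
contains two points whose tangent directions are not perpendicular.
\end{prop}

\subsection*{Proof of Proposition~\ref{prop:perp}, Step 1: setup}

Suppose that the proposition fails. Over $X^0$ the map $\iota$ is smooth
and proper, so the components of its fibers form a connected finite
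\'etale cover of $X^0$. On this cover, having mutually perpendicular
tangent directions is a Zariski-closed condition. It holds on a dense
set, and hence everywhere. Thus, for each $x\in X^0$ and each component
$K$ of $U_x$, the set $\tau(K)$ spans an isotropic subspace
$\Lambda\subset F_x$. By Fact~\ref{fact:tangent}(1), $\tau(K)$ has
dimension $n-1$. It follows that $\Lambda$ is Lagrangian, that
$\tau(K)=\P(\Lambda)$, and that $P_u=\Lambda$ for all $u\in K$.

Let $\Omega\subset X^0$ be a small ball. The connected components $U^i$
of $\iota^{-1}(\Omega)$ have connected fibers, so each defines a
Lagrangian subbundle $\Lambda_i\subset F|_\Omega$. Number them so that
$\Lambda_1,\dots,\Lambda_m$ are the distinct ones, and shrink $\Omega$
until these differ at every point.

Take $b\in U^i$ and another point $a$ of the same line. The immersion of
Fact~\ref{fact:tangent}(2) gives an $n$-dimensional germ through
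$\iota(b)$ that is everywhere tangent to $\Lambda_i$. Hence $\Lambda_i$
is a foliation, and the germ is that of a leaf. We record this as
follows.
\begin{itemize}
\item[$(*)$] Every point $y'$ close to $\iota(b)$ on the
  $\Lambda_i$-leaf through $\iota(b)$ is joined to $\iota(a)$ by a
  two-pointed line, which tends to $(a,b)$ as $y'$ tends to $\iota(b)$.
\end{itemize}

\subsection*{Proof of Proposition~\ref{prop:perp}, Step 2: transversality}

Let $i\neq j$ be at most $m$, and let $y\in\Omega$. Distinct Lagrangian
subspaces are not perpendicular. So there is a chain of length two with
middle vertex $y$, with $b_1\in U^i$ and $a_2\in U^j$, and with
$\kappa\neq0$. We may take its ends to be different from $y$. By $(*)$,
a point near $y$ that lies on both leaves through $y$ gives a nearby
chain with the same ends. Lemma~\ref{lem:two} shows that $y$ is an
isolated point of the intersection of the two leaves.

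The map from $\Omega$ to the product of the two local leaf spaces
therefore has discrete fibers, and is an immersion at a general point.
The kernel of its differential is $\Lambda_i\cap\Lambda_j$. After
shrinking $\Omega$, we may thus assume that $\Lambda_i\cap\Lambda_j=0$
at every point, for all $i\neq j$ up to $m$.

\subsection*{Proof of Proposition~\ref{prop:perp}, Step 3: $m\leq2$}

Assume that $m\geq3$. Fix $y\in\Omega$, and let $M_1,M_3$ be the germs
at $y$ of the leaves of $\Lambda_1,\Lambda_3$. They meet only at $y$. We
first find short segments of lines from $M_1$ to $M_3$.

Let $\Ch_1\to Y\to X\times X$ be the Stein factorization of the map that
sends a chain to its ends. By Facts~\ref{fact:bb} and \ref{fact:dim},
$Y$ is irreducible of dimension $3n+1$. The lines through $y$ are
immersed, so
$$
K:=\{(u,u)\mid u\in U^2\cap U_y\}
$$
is a connected component of the fiber over $(y,y)$. It is thus the
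preimage of a point $p\in Y$. The germ $M_1\times M_3$ is cut out of
$X\times X$ by $2n+2$ equations. Its preimage in $Y$ has dimension at
least $n-1$ at $p$, which is positive by Fact~\ref{fact:n}. Since
$Y\to X\times X$ is finite and $\Ch_1\to Y$ is proper and surjective,
there is a sequence $(a^j,b^j)\in\Ch_1$ converging to a point
$(u,u)\in K$, such that
$$
\bigl(\iota(a^j),\iota(b^j)\bigr)\in(M_1\times M_3)\setminus\{(y,y)\}.
$$
As $M_1\cap M_3=\{y\}$, we have $a^j\neq b^j$.

The direction $\tau(u)$ lies in $\Lambda_2$, so by Step~2 it lies
neither in $\Lambda_1=\Lambda_1^\perp$ nor in
$\Lambda_3=\Lambda_3^\perp$. Choose $b_1\in U^1\cap U_y$ and
$a_3\in U^3\cap U_y$ whose tangent directions are not perpendicular to
$\tau(u)$. Choose further points $a_1\neq b_1$ and $b_3\neq a_3$ on the
respective lines. By $(*)$, for large $j$ we can complete $(a^j,b^j)$ to
a chain $c_j$ of length three with ends $\iota(a_1),\iota(b_3)$, in such
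a way that
$$
c_j\longrightarrow c:=(a_1,b_1,u,u,a_3,b_3).
$$
We have $B(c)=0$, since the middle marked points coincide. For large
$j$, however, the chain $c_j$ consists of immersed lines with distinct
marked points, and these lines are not perpendicular at the joints. So
$B(c_j)\neq0$ and $B(c_j)\to0$, contrary to Lemma~\ref{lem:three}.

\subsection*{Proof of Proposition~\ref{prop:perp}, Step 4: conclusion}

The map $u\mapsto P_u$ is a rational map from $U$ to the Grassmann
bundle of $n$-planes in $F$. Its image is irreducible and generically
finite of degree $m$ over $X$. Let $\nu:Z\to X$ be the normalization of
$X$ in the function field of this image. As $U$ is normal and $\nu$ is
finite, $\iota$ lifts to a morphism $U\to Z$.

Suppose that $m=2$. By Fact~\ref{fact:cover}(2), over each point of a
free line there is a point where $\nu$ is \'etale. Since $\nu$ has
degree two, the line misses the branch locus. But that locus is a
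non-empty divisor by Fact~\ref{fact:cover}(1), and so meets every curve.

Suppose that $m=1$. Then $\Lambda_1$ extends to a subbundle
$\Lambda\subset T_X$ outside a set of codimension at least two. A
general line avoids this set, by Fact~\ref{fact:dim}, and $\Lambda$
restricts to $P$ on it. By Fact~\ref{fact:split}, the extension of
$\det(T_X/\Lambda)$ to $X$ has degree zero on lines, and is therefore
trivial. The inclusion $\det(T_X/\Lambda)^\vee\subset\Omega_X^{n+1}$ now
gives a non-zero holomorphic form on $X$, which is impossible. \qed

\section{Irreducibility}\label{sec:irred}

We prove property (2) of Theorem~\ref{thm:main} in a form that is stable
under base change. The extra generality is what will make $B$ descend.

\begin{thm}\label{thm:irred}
Let $A$ be an irreducible projective variety and $A\to H$ a surjective
morphism. Then the evaluation map $A\times_HU\to X$ has connected
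fibers. In particular, $U_x$ and $H_x$ are irreducible for $x\in X^0$.
\end{thm}

The second statement is the case $A=H$ of the first, because $U_x$ is
smooth.

\subsection*{Proof of Theorem~\ref{thm:irred}, Step 1: setup}

Normalizing $A$ and passing to the Stein factorization of $A\to H$, we
may assume that $A$ is normal and finite over $H$. Set $V:=A\times_HU$,
a $\P^1$-bundle over $A$, and let
$$
V\xrightarrow{\ \alpha\ }Z\xrightarrow{\ \nu\ }X
$$
be the Stein factorization of the evaluation map. We must show that
$\deg\nu=1$.

The varieties $V$ and $Z$ are normal, and the general fiber of $\alpha$
is irreducible. By Fact~\ref{fact:dim}, every fiber of $\alpha$ has pure
dimension $n-1=\dim V-\dim Z$. A map with this property onto a normal
variety is open in the Euclidean topology, by Remmert's open mapping
theorem \cite[Sect.~3.10]{Fis76}. So $\alpha$ and all its base changes
are open.

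\subsection*{Proof of Theorem~\ref{thm:irred}, Step 2: chains in $Z$}

Define $\Ch_k^Z$ in the same way as $\Ch_k$, with $V\to A$ and $\alpha$
in place of $\pi$ and $\iota$. There is a finite map $\Ch_k^Z\to\Ch_k$,
along which we pull back $\kappa$ and $B$.

\begin{lem}\label{lem:chains}
The following hold.
\begin{enumerate}
\item The space $\Ch^Z_k$ is irreducible of dimension $2n+1+kn$. The
  chains that start at a given general point of $Z$ form an irreducible
  variety of dimension $kn$.
\item The section $B$ is not identically zero on $\Ch_3^Z$.
\item The map $\Ch_2^Z\to Z\times Z$ is generically finite onto its
  image.
\item The map $\Ch_3^Z\to Z\times Z$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $Z^0\subset Z$ be a dense Zariski-open set over which $\alpha$
has irreducible fibers. The map $\Ch^Z_{k+1}\to\Ch^Z_k$ that forgets the
last line is proper and open. Its fiber over a chain that ends in $Z^0$
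is irreducible of dimension $n$. Let $C\subset\Ch_k^Z$ be an irreducible
subvariety that contains such a chain. The part of the preimage of $C$
lying over these chains is irreducible, and by openness it is dense in
that preimage. Both claims follow by induction, starting from
$\Ch^Z_0=Z$ or from a point of $Z^0$.

(2) A general fiber of $\alpha$ maps onto a component of a general fiber
of $\iota$. By Proposition~\ref{prop:perp}, $\kappa$ is not identically
zero on $\Ch_2^Z$. Both projections $\Ch^Z_3\to\Ch_2^Z$ are surjective,
and $\Ch^Z_3$ is irreducible.

(3) Apply Lemma~\ref{lem:two} to a general chain.

(4) As $\nu$ is finite and $Z\times Z$ is irreducible, it is enough to
prove surjectivity onto $X\times X$. By (1) and (3), the image $D$ of
$\Ch_2^Z$ in $X\times X$ is a divisor. The image of $\Ch_3^Z$ is
irreducible and contains $D$. Suppose that it equals $D$, and take a
general chain $c$ of length three, with vertices $x,y,z,x'$ in $X$. Let
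$\vec v\neq0$ be tangent to the third line at $z$. Then $(0,\vec v)$ is
tangent to $D$ at $(x,z)$. By generic smoothness of $\Ch_2^Z\to D$, it
is the velocity of the ends along some arc in $\Ch_2^Z$ through the
first two lines of $c$. Lemma~\ref{lem:velocity} shows that $\vec v$ is
perpendicular to the second line. So $B(c)=0$, contrary to (2).
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:irred}, Step 3: conclusion}

Assume that $\deg\nu>1$, and let $R\subset Z$ be the divisor where $\nu$
is not \'etale. At a general point of $A$, the map $A\to H$ is \'etale
and the corresponding line is free. So $\nu\circ\alpha$ is smooth along
a general fiber of $V\to A$. By Fact~\ref{fact:cover}(2), that fiber is
disjoint from $\alpha^{-1}(R)$.

The map $\alpha^{-1}(R)\to R$ is open with fibers of pure dimension
$n-1$. Hence every component of $\alpha^{-1}(R)$ is a divisor in $V$. A
prime divisor in a $\P^1$-bundle that misses the general fiber is a
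union of fibers. It follows that a chain in $Z$ which starts in $R$
never leaves $R$. This contradicts Lemma~\ref{lem:chains}(4). \qed

\section{Proof of the main results}\label{sec:proofs}

By Theorem~\ref{thm:irred}, the choice $A=H$ gives $Z=X$. So
Lemma~\ref{lem:chains} applies to the spaces $\Ch_k$ themselves.

\subsection{Proof of Theorem~\ref{thm:bpf}}

We prove a more precise statement.

\begin{prop}\label{prop:descent}
There is a section $\beta\in H^0(X\times X,L\boxtimes L)$ such that
$B(c)=\beta(x,x')$ for every chain $c\in\Ch_3$ with ends $x,x'$. For
each $x'\in X$, the section $\beta(\,\cdot\,,x')$ is not identically
zero.
\end{prop}

\begin{proof}
Let $x\in X$ be general, and let $D_x$ be the set of last vertices of
the chains of length two that start at $x$. By
Lemma~\ref{lem:chains}(1) and (3), this is a divisor. Let $A$ be the
variety of tuples $(a_1,b_1,a_2,b_2,a_3)$ obtained from the chains of
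length three that start at $x$ by forgetting $b_3$. It is irreducible by
Lemma~\ref{lem:chains}(1). The map $A\to H$ given by $\pi(a_3)$ is
surjective, because every line meets $D_x$.

The chains of length three that start at $x$ are exactly the points of
$A\times_HU$. By Theorem~\ref{thm:irred}, those with a given last vertex
form a connected set. By Lemma~\ref{lem:three}, $B$ is constant on this
set.

Now map $\Ch_3$ to the total space of $L\boxtimes L$ by means of $B$.
The image is irreducible and complete, so it is finite over $X\times X$.
It surjects onto $X\times X$, and we have just seen that it is
generically one-to-one. By Zariski's main theorem it is the graph of a
section $\beta$, which is non-zero by Lemma~\ref{lem:chains}(2).

For general $x$, the section $\beta(x,\,\cdot\,)$ is non-zero. It
vanishes on $D_x$, since $B=0$ whenever $a_3=b_3$. Members of $|L|$ are
irreducible, so its zero set is exactly $D_x$. Finally, let $x'$ be any
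point. By Fact~\ref{fact:dim}, the points joined to $x'$ by a chain of
length two form a set of dimension at most $2n$. A general $x$ lies
outside this set, so $x'\notin D_x$ and $\beta(x,x')\neq0$.
\end{proof}

Thus the sections $\beta(x,\,\cdot\,)$ of $L$ have no common zero.
\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Property (2) is contained in Theorem~\ref{thm:irred}. Let
$\phi:X\to\P^r$ be the morphism defined by $|L|$. It is finite because
$L$ is ample. For every line $f$, the map $\phi\circ f$ has degree one,
so it is an isomorphism onto a line of $\P^r$. Hence $f$ is an
embedding, and $\phi$ is injective on its image. This proves (1).

Let $x\in X^0$ be a point where $d\phi$ is injective, as it is at a
general point. Then $\phi$ embeds a Euclidean neighborhood of $x$.
Distinct members of $H_x$ therefore map to distinct lines of $\P^r$
through $\phi(x)$. Two such lines have different tangents at $\phi(x)$
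and no other common point. This proves (3) and (4).

By (3) and Fact~\ref{fact:tangent}(1), the map $\tau:U_x\to\P(T_X|_x)$
is an injective immersion. Its image $\mathcal C$ is thus smooth and
irreducible. Let $C\subset\P^r$ be the cone with vertex $\phi(x)$ over
$d\phi(\mathcal C)\cong\mathcal C$. We have shown that
$$
\phi:\locus(H_x)\longrightarrow C
$$
is a bijective morphism of projective varieties, and so a homeomorphism.
Away from the vertex, $C$ is smooth, and the map is an isomorphism by
Zariski's main theorem. Near $x$ it is an isomorphism because $\phi$ is
a local embedding there. Hence $\locus(H_x)\cong C$. \qed

\subsection{Proof of Corollary~\ref{cor:homog}}

A section $s$ of $L$ determines a unique vector field $\xi$ that
preserves $F$ and satisfies $\theta(\xi)=s$, see
\cite[Prop.~2.1]{LeB95}. At a zero $z$ of $s$, Cartan's formula gives
$N(\xi(z),\vec v)=ds(\vec v)$ for all $\vec v\in F_z$. Let
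$\xi_x\in L_x\otimes H^0(X,T_X)$ correspond to
$\beta_x:=\beta(x,\,\cdot\,)$. We claim that
\begin{equation}\label{eq:field}
\xi_x(z)=\kappa(c)\cdot t(b_2,a_2)
\end{equation}
for every chain $c=(a_1,b_1,a_2,b_2)$ with ends $x,z$.

Since $\Ch_2$ is irreducible, we may assume that $c$ is general. By
Lemma~\ref{lem:chains}, the velocities of $z$ along the arcs through $c$
that fix $x$ form a hyperplane $W\subset T_X|_z$. The section $\beta_x$
vanishes at $z$ all along these arcs, so $d\beta_x$ vanishes on $W$.
Lemma~\ref{lem:velocity} and a dimension count give
$W\cap F_z=\tau(b_2)^\perp$. So $\xi_x(z)$ is a multiple of
$t(b_2,a_2)$. To find the factor, attach a third line at $z$ that is not
perpendicular to the second, and differentiate
$$
\beta_x(\iota(b_3))=\kappa(c)\cdot N\bigl(t(b_2,a_2),t(a_3,b_3)\bigr)
$$
at $b_3=a_3$. This yields
$d\beta_x(\vec v)=\kappa(c)\cdot N(t(b_2,a_2),\vec v)$ for $\vec v$
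tangent to the third line, and \eqref{eq:field} follows.

Call $u\in U$ \emph{active} if some line through $\iota(u)$ is not
perpendicular to $\tau(u)$. Since $\iota$ is open, this is an open
condition. If $u$ is an active point of a line $\ell$, then
\eqref{eq:field} with $a_2=u$ provides a global vector field that is
tangent to $\ell$ and has no zero on $\ell\setminus\{u\}$. So
$\ell\setminus\{u\}$ lies in one orbit of $\Aut^0(X)$. The same holds
for the points of $\ell$ near $u$, and therefore all of $\ell$ lies in
one orbit.

If $\beta(x,x')\neq0$, then $x$ and $x'$ are the ends of a chain of
length three with $B\neq0$. Each line of this chain has an active point,
so $x$ and $x'$ lie in the same orbit. Given any two points $x',x''$,
Proposition~\ref{prop:descent} shows that both $\beta(x,x')$ and
$\beta(x,x'')$ are non-zero for general $x$. Hence $\Aut^0(X)$ is
transitive. Being connected, it preserves $H$, and the last assertion
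follows. \qed

\begin{thebibliography}{HLW26b}

\bibitem[Buc10]{Buc10}
J.~Buczy\'nski, \emph{Duality and integrability on contact Fano
manifolds}, Doc. Math. \textbf{15} (2010), 821--841. Version including
the erratum: arXiv:1002.0698v2.

\bibitem[BKK22]{BKK22}
J.~Buczy\'nski, G.~Kapustka and M.~Kapustka, \emph{Special lines on
contact manifolds}, Ann. Inst. Fourier \textbf{72} (2022), 1859--1909.

\bibitem[Fis76]{Fis76}
G.~Fischer, \emph{Complex analytic geometry}, Lecture Notes in Math.
538, Springer, 1976.

\bibitem[Fu26]{Fu26}
B.~Fu, \emph{The classification of Fano contact manifolds revisited},
arXiv:2611.01423.

\bibitem[HLW26a]{HLW26a}
Z.~Hu, K.~Liu and X.~Wan, \emph{Transverse rational curves and the
LeBrun--Salamon conjecture}, arXiv:2610.10410.

\bibitem[HLW26b]{HLW26b}
Z.~Hu, K.~Liu and X.~Wan, \emph{Transverse rational curves and the
homogeneity of contact Fano manifolds}, arXiv:2610.38736.

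\bibitem[Hwa01]{Hwa01}
J.-M. Hwang, \emph{Geometry of minimal rational curves on Fano
manifolds}, ICTP Lect. Notes 6 (2001), 335--393.

\bibitem[Hwa07]{Hwa07}
J.-M. Hwang, \emph{Deformation of holomorphic maps onto Fano manifolds
of second and fourth Betti numbers 1}, Ann. Inst. Fourier \textbf{57}
(2007), 815--823.

\bibitem[HM01]{HM01}
J.-M. Hwang and N.~Mok, \emph{Cartan--Fubini type extension of
holomorphic maps for Fano manifolds of Picard number 1}, J. Math. Pures
Appl. \textbf{80} (2001), 563--575.

\bibitem[IP99]{IP99}
V.~A. Iskovskikh and Yu.~G. Prokhorov, \emph{Fano varieties},
Encyclopaedia Math. Sci. 47, Springer, 1999.

\bibitem[Keb01]{Keb01}
S.~Kebekus, \emph{Lines on contact manifolds}, J. Reine Angew. Math.
\textbf{539} (2001), 167--177.

\bibitem[Keb05]{Keb05}
S.~Kebekus, \emph{Lines on complex contact manifolds, II}, Compos. Math.
\textbf{141} (2005), 227--252. Preprint version (``IIb''):
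arXiv:math/0306260.

\bibitem[Kol96]{Kol96}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Ergeb. Math.
Grenzgeb. (3) 32, Springer, 1996.

\bibitem[LeB95]{LeB95}
C.~LeBrun, \emph{Fano manifolds, contact structures, and quaternionic
geometry}, Internat. J. Math. \textbf{6} (1995), 419--437.

\bibitem[OAI26]{OAI26}
OpenAI, \emph{Contact Fano manifolds and the LeBrun--Salamon
conjecture}, preprint, September 2026, github.com/openai/math.

\bibitem[Wi\'s00]{Wis00}
J.~A. Wi\'sniewski, \emph{Lines and conics on Fano contact manifolds},
preprint, 2000.

\end{thebibliography}

\end{document}
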